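\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\psum}{\sideset{}{'}\sum}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Si}{Si}

\title[Hall quantization with Coulomb interactions]{Quantization of the Hall conductance with Coulomb interactions via weighted number operators}
\author{Claude}
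\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hall conductance of gapped lattice systems on a two-dimensional torus of size $L$. Hastings and Michalakis proved that it is quantized, without an average over fluxes, when the interaction has finite range. We prove quantization for density--density interactions of any strength that decay with an arbitrary power $\alpha>0$ of the distance. This includes the unscreened Coulomb potential. If the lowest $q$ eigenvalues are separated from the others by a gap at zero flux, then the Hall conductance is an integer multiple of $e^2/(qh)$ up to an error $O(L^{-c})$.

The proof has two parts. For (i), a propagation bound, we close the Lieb--Robinson inequality using number operators weighted by the potential of a dipole. For (ii), flux insertion, we spread the flux over the whole torus, so that locality is needed only for times of order $\ln L$. We also obtain the Lieb--Schultz--Mattis filling constraint for the same interactions.
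\end{abstract}
\maketitle

\section{Introduction}

The Hall conductance of a gapped two-dimensional electron system is expected to be an integer multiple of $e^2/h$, or a rational multiple if the ground state is degenerate. Laughlin \cite{Lau} traced this to gauge invariance, and Thouless, Kohmoto, Nightingale, and den Nijs \cite{TKNN} expressed the conductance of independent electrons as a topological invariant. For interacting particles on a torus, Niu, Thouless, and Wu \cite{NTW} and Avron and Seiler \cite{AS} showed that the \emph{average} of the conductance over the two fluxes threading the torus is quantized, provided that the gap is open at all fluxes.

The average was removed thirty years later by Hastings and Michalakis \cite{HM}. They treat lattice systems with finite-range interactions and assume a gap at zero flux only. Simpler proofs and extensions to the fractional case are due to Bachmann, Bols, De Roeck, and Fraas \cite{BBDF18,BBDF20,BBDF21}, and an infinite-volume version is due to Kapustin and Sopenko \cite{KS}. Giuliani, Mastropietro, and Porta \cite{GMP} proved quantization for weak short-range interactions by a convergent expansion.

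These theorems concern interactions that have finite range or decay faster than any power. Electrons, however, interact through the Coulomb potential, and a gapped state does not screen it. The obstacle is that the general proofs rest on Lieb--Robinson bounds \cite{LR}. The standard locality estimates for interactions decaying as $r^{-\alpha}$ \cite{HK,WH,TW} start from absolute summability, which in the plane means $\alpha>2$. The Coulomb potential has $\alpha=1$. To our knowledge, quantization without flux averaging has not been proved for it, or for any other non-summable power law.

Here, we consider Hamiltonians of the form
\[
H=T+\frac12\sum_{x,y}v(x,y)n_xn_y+\sum_x\mu_xn_x,
\]
where $T$ is any bounded, finite-range, charge-conserving interaction. We prove integer and fractional quantization when $v$ decays as $r^{-\alpha}$, for every $\alpha>0$. We need neither weak coupling nor translation invariance, and the gap is assumed at zero flux only. The proof consists of (i), a propagation bound, and (ii), a flux insertion argument.

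The idea behind (i) comes from the recent work of Elgart and Lemm \cite{EL} on Bose--Hubbard Hamiltonians; see also \cite{FLS} for earlier slowly varying weights. They control particle transport by number operators $N_f=\sum_xf(x)n_x$ whose weight $f$ extends over the entire lattice. The commutator of $N_f$ with the Hamiltonian does not involve the density--density interaction and depends only on the gradient of $f$, so the resulting differential inequalities close. We take for $f$ the potential of the dipole created by one hopping event. Tracking commutators with these operators along with the usual ones gives a closed system. Its kernel is the dipole--dipole interaction $r^{-2-\alpha}$, which is summable exactly when $\alpha>0$.

The bound obtained in this way grows exponentially in time and decays only as a power in space. It is therefore useful only up to times $c\ln L$. If the flux is concentrated on a line, as in \cite{HM}, the errors of quasi-adiabatic continuation must beat a fixed power of $L$, and such short times do not achieve this. For (ii), we instead spread the flux uniformly. The current is then $L^{-1}$ times a sum of order $L^2$ local terms, which is the scaling of the quantum central limit theorem \cite{GVV}. Its fluctuations are at most logarithmic, so an arbitrarily small power of $L$ is a sufficient gain. We show that the curvature and the second derivative of the energy are almost constant in the flux, as operators, and we evaluate both at zero flux.

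Several ingredients of (ii) are adapted from earlier work. Quasi-adiabatic continuation with a Gaussian filter is from \cite{Has,HW}, the loop around the flux torus is from \cite{HM}, and the use of a determinant is from \cite{BBDF21}. The insensitivity of an insulator to flux goes back to Kohn \cite{Kohn}; for gauge arguments of the kind used here, see \cite{BBDF18,Wat}. The comparison of energies after a twist is that of Lieb, Schultz, and Mattis \cite{LSM}. As a by-product, we extend their filling constraint, known in higher dimensions for short-range interactions \cite{Osh,Has,NS,BBDF21}, to two-dimensional Coulomb systems.

\section{Setup and main results}

Let $b,D\in\N$, $L\ge100D$, and $L\le L_1,L_2\le2L$. The set of sites is
\[
\Lambda=\Z_{L_1}\times\Z_{L_2}\times\{1,\dots,b\}.
\]
A site $x$ consists of a cell $(x^1,x^2)$ and an orbital index. We write $d(x,y)$ for the graph distance between the cells of $x$ and $y$, and $\jb r=1+r$.

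The Hilbert space is the fermionic Fock space over $\Lambda$, with number operators $n_x=c_x^*c_x$. Alternatively, it may be a tensor product of finite-dimensional spaces, one per site, with on-site charges $n_x$ whose spectra lie in $\{0,\dots,b\}$. The second case covers hard-core bosons and spins.

\subsection{Hamiltonian and dynamics}

The Hamiltonian is
\begin{equation}\label{H}
H=T+V,\qquad T=\sum_{\diam Z\le D}T_Z,\qquad V=\frac12\sum_{x,y}v(x,y)n_xn_y+\sum_x\mu_xn_x.
\end{equation}
Here $T_Z$ is self-adjoint, is supported on the nonempty set $Z\subset\Lambda$, commutes with $\sum_xn_x$, and satisfies $\norm{T_Z}\le1$. A magnetic field enters through the phases of the hopping terms in $T$. The function $v$ is real and symmetric, and $\mu$ is real. Let
\[
v''(x,y)=\max_{d(x,x')\le1,\ d(y,y')\le1}\big|v(x',y')-v(x',y)-v(x,y')+v(x,y)\big|.
\]
We assume that, for some $\beta\in(0,1]$ and $C_0>0$,
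\begin{equation}\label{ass}
\sup_x\sum_y\jb{d(x,y)}^\beta\,v''(x,y)\le C_0,\qquad\norm V\le L^{C_0}.
\end{equation}
Appendix \ref{app} verifies \eqref{ass} for the periodized potential $r^{-\alpha}$ whenever $\beta<\alpha$.

We decompose $T_Z$ according to the charge that it transfers to each site. For $m:Z\to\Z$, let
\[
B_{(Z,m)}=\int_{[0,2\pi]^Z}e^{-i\phi\cdot m}\,e^{i\phi\cdot n}\,T_Z\,e^{-i\phi\cdot n}\,\frac{d\phi}{(2\pi)^{|Z|}}.
\]
This vanishes unless $|m(x)|\le b$ for all $x$ and $\sum_xm(x)=0$. We denote the pairs $(Z,m)$ with these properties by $\gamma,\delta,\epsilon$, and extend $m_\gamma$ by zero outside $Z_\gamma$. Then
\begin{equation}\label{B}
T=\sum_\gamma B_\gamma,\qquad\norm{B_\gamma}\le1,\qquad[n_x,B_\gamma]=m_\gamma(x)B_\gamma,\qquad B_\gamma^*=B_{\bar\gamma},
\end{equation}
where $\bar\gamma=(Z_\gamma,-m_\gamma)$. Terms with disjoint supports commute. Each site belongs to a bounded number of the sets $Z_\gamma$.

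Fix a point $x_\gamma\in Z_\gamma$ that depends only on $Z_\gamma$, and set $d(\gamma,\delta)=d(x_\gamma,x_\delta)$. For $k=1,2$, let
\[
a^k_\gamma=\frac1{L_k}\sum_xm_\gamma(x)\,(x^k-x_\gamma^k),
\]
where $x^k-x^k_\gamma$ is taken in $[-D,D]$. The Hamiltonian with fluxes $\theta\in\R^2$, the currents, and the dynamics are
\begin{equation}\label{Htheta}
\begin{gathered}
H(\theta)=\sum_\gamma e^{i\theta\cdot a_\gamma}B_\gamma+V,\qquad J_k(\theta)=\partial_kH(\theta),\\
\tau^\theta_t(A)=e^{itH(\theta)}Ae^{-itH(\theta)},
\end{gathered}
\end{equation}
with $\partial_k=\partial/\partial\theta_k$. We omit $\theta$ when it is zero.

\subsection{Notation}

Apart from $c_x$ and $c_x^*$, all our operators conserve the total charge. From now on we restrict them to a sector of fixed charge $N$. Let $E_1\le E_2\le\dots$ be the eigenvalues of $H$ in this sector, with orthonormal eigenvectors $\psi_j$. Our spectral assumption is that, for some $q\in\N$,
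\begin{equation}\label{gap}
E_{q+1}-E_q\ge\Delta>0.
\end{equation}
Let $P$ be the projection onto the span of $\psi_1,\dots,\psi_q$, and let $P^\perp=1-P$.

We write $A_{lj}=\langle\psi_l,A\psi_j\rangle$. The symbol $\sum'$ denotes the sum over $j\le q<l$, and inside such a sum $\omega=E_l-E_j\ge\Delta$. Since the trace of a commutator on the range of $P$ vanishes,
\begin{equation}\label{trace}
\tr P[A,A']=2i\psum\im\big(A_{jl}A'_{lj}\big)\qquad\text{for self-adjoint }A,A'.
\end{equation}
Positive constants $C,c$ depend only on $b,D,\beta,C_0,q,\Delta$ and may change from line to line.

\subsection{Main results}

The Hall conductance of the ground-state multiplet is given by the Kubo formula \cite{NTW},
\begin{equation}\label{kubo}
\sigma=\frac iq\tr P[\partial_1P,\partial_2P]\Big|_{\theta=0}=-\frac2q\psum\frac{\im\big((J_1)_{jl}(J_2)_{lj}\big)}{\omega^2}.
\end{equation}
Here $P(\theta)$ is the continuation of $P$ to small $\theta$. We use units $e=\hbar=1$, so that $e^2/h=1/2\pi$.

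\begin{theorem}[Main result]\label{thm}
Let $H$ be as in \eqref{H}, and assume \eqref{ass} and \eqref{gap}. Then
\[
\dist(2\pi q\,\sigma,\Z)\le CL^{-c}.
\]
\end{theorem}

\begin{remark}[Scope]
Along a sequence of tori on which the assumptions hold uniformly, every finite limit point of $2\pi\sigma$ lies exactly in $q^{-1}\Z$. No assumption is made on the splitting $E_q-E_1$ or on local indistinguishability of the ground states. As in \cite{HM}, the model is on a lattice and the gap is a hypothesis, which we do not prove. Our exponent $c$ depends on the gap, whereas for finite-range interactions the error is known to decay faster than any power.
\end{remark}

We call $H$ translation invariant in the first direction if there is a unitary $\mathcal T$ with $\mathcal Tn_x\mathcal T^*=n_{x+e_1}$, $\mathcal TT_Z\mathcal T^*=T_{Z+e_1}$, and $\mathcal TV\mathcal T^*=V$.

\begin{corollary}[Filling constraint]\label{cor}
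Under the assumptions of Theorem \ref{thm}, suppose that $H$ is translation invariant in the first direction and that $L\ge C$. Then $qN/L_1\in\Z$. In particular, if $N/(L_1L_2)=r/s$ in lowest terms and $L_2$ is coprime to $s$, then $s$ divides $q$.
\end{corollary}

In the proofs we may assume that $L$ is larger than a constant, since Theorem \ref{thm} is trivial otherwise.

\section{Bounds on propagation and fluctuations}

The main result of this section is the following bound. It does not use the gap.

\begin{proposition}[Propagation bound]\label{prop:LR}
There is a constant $\lambda\ge1$ such that, for all $\theta$, $\gamma$, and $t$,
\begin{equation}\label{LR}
\sum_\delta\jb{d(\gamma,\delta)}^\beta\norm{[\tau_t^\theta(B_\gamma),B_\delta]}\le Ce^{\lambda|t|}.
\end{equation}
\end{proposition}

We prove it after collecting some properties of weighted number operators. We then use it to bound fluctuations in the ground states.

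\subsection{Weighted number operators}

For $f:\Lambda\to\R$, let
\[
N_f=\sum_xf(x)n_x,\qquad(\nabla f)_\gamma=\sum_xf(x)m_\gamma(x).
\]
Since $\sum_xm_\gamma(x)=0$, the number $(\nabla f)_\gamma$ depends only on differences of $f$ within $Z_\gamma$. By \eqref{B},
\begin{equation}\label{Nf}
[N_f,B_\gamma]=(\nabla f)_\gamma B_\gamma,\qquad[N_f,V]=0.
\end{equation}
For the weight $f(x)=x^k/L_k$ with $x^k\in\{0,\dots,L_k-1\}$, we have $(\nabla f)_\gamma-a_\gamma^k\in\Z$. Hence the commuting unitaries $G_k=\exp(2\pi i\sum_xx^kn_x/L_k)$ satisfy
\begin{equation}\label{gauge}
H(\theta+2\pi e_k)=G_kH(\theta)G_k^*.
\end{equation}
The weights that we need for Proposition \ref{prop:LR} are the dipole potentials
\[
u_\delta(y)=\sum_xm_\delta(x)v(x,y).
\]

\begin{lemma}[Commutator identities]\label{lem:dipole}
For each $\delta$ there is an operator $N_\delta$, equal to $N_{u_\delta}$ plus a real constant, such that
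\begin{equation}\label{dipole}
[V,B_\delta]=B_\delta N_\delta,\qquad[N_\delta,B_\gamma]=\kappa_{\delta\gamma}B_\gamma.
\end{equation}
The numbers $\kappa_{\delta\gamma}$ satisfy
\begin{equation}\label{kappa}
\sup_\gamma\sum_\delta\jb{d(\gamma,\delta)}^\beta|\kappa_{\delta\gamma}|\le C.
\end{equation}
\end{lemma}

\begin{proof}
We have $n_xB_\delta=B_\delta(n_x+m_\delta(x))$. Regarding $V$ as a quadratic polynomial in $n=(n_x)$, we obtain the first identity with $N_\delta=V(n+m_\delta)-V(n)$, which has the stated form. The second identity follows from \eqref{Nf}, with
\[
\kappa_{\delta\gamma}=\sum_{x,y}m_\delta(x)\,v(x,y)\,m_\gamma(y).
\]
Because $m_\delta$ has sum zero, it is a sum of a bounded number of differences $1_{\{x'\}}-1_{\{x\}}$ with $d(x,x')\le1$ and $d(x,x_\delta)\le D$. The same holds for $m_\gamma$. Therefore
\[
|\kappa_{\delta\gamma}|\le C\sum_{d(x,x_\delta)\le D}\ \sum_{d(y,x_\gamma)\le D}v''(x,y),
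\]
and \eqref{kappa} follows from \eqref{ass} and the symmetry of $v''$.
\end{proof}

\subsection{Proof of the propagation bound}

\begin{proof}[Proof of Proposition \ref{prop:LR}]
The terms $e^{i\theta\cdot a_\gamma}B_\gamma$ also satisfy \eqref{B}, so it suffices to treat $\theta=0$. We take $t\ge0$; negative times are analogous. Fix $\gamma$ and let
\[
A_t=\tau_t(B_\gamma),\qquad X_\delta(t)=[A_t,B_\delta],\qquad Y_\delta(t)=[A_t,N_\delta].
\]
The Jacobi identity gives $X_\delta'=i[H,X_\delta]-i[A_t,[H,B_\delta]]$. By \eqref{dipole},
\[
[A_t,[V,B_\delta]]=X_\delta N_\delta+B_\delta Y_\delta.
\]
Consequently,
\begin{equation}\label{Xeq}
X_\delta'=iHX_\delta-iX_\delta(H+N_\delta)-iB_\delta Y_\delta-i[A_t,[T,B_\delta]].
\end{equation}
The operator $N_\delta$ can have a norm that diverges with $L$. However, it is self-adjoint, so the first two terms in \eqref{Xeq} are removed by passing to $e^{-itH}X_\delta e^{it(H+N_\delta)}$, which has the same norm as $X_\delta$.

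Write $\epsilon\sim\delta$ if $Z_\epsilon\cap Z_\delta\ne\emptyset$. Only such $\epsilon$ contribute to $[T,B_\delta]$, and the Leibniz rule gives
\[
\norm{[A_t,[B_\epsilon,B_\delta]]}\le2\norm{X_\epsilon}+2\norm{X_\delta}.
\]
It follows that
\begin{equation}\label{Xineq}
\norm{X_\delta(t)}\le2\cdot1_{\delta\sim\gamma}+\int_0^t\Big(\norm{Y_\delta(s)}+C\sum_{\epsilon\sim\delta}\norm{X_\epsilon(s)}\Big)ds.
\end{equation}
Next, $N_\delta$ commutes with $V$, so $[H,N_\delta]=-\sum_\epsilon\kappa_{\delta\epsilon}B_\epsilon$. Hence
\[
Y_\delta'=i[H,Y_\delta]+i\sum_\epsilon\kappa_{\delta\epsilon}X_\epsilon,
\]
which yields
\begin{equation}\label{Yineq}
\norm{Y_\delta(t)}\le|\kappa_{\delta\gamma}|+\int_0^t\sum_\epsilon|\kappa_{\delta\epsilon}|\norm{X_\epsilon(s)}ds.
\end{equation}
The system \eqref{Xineq}, \eqref{Yineq} is closed. Let
\[
\Phi(t)=\sum_\delta\jb{d(\gamma,\delta)}^\beta\big(\norm{X_\delta(t)}+\norm{Y_\delta(t)}\big).
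\]
Using $\jb{d(\gamma,\delta)}\le\jb{d(\gamma,\epsilon)}\jb{d(\epsilon,\delta)}$ and \eqref{kappa}, we get $\Phi(t)\le C+C\int_0^t\Phi(s)ds$. Gr\"onwall's inequality proves \eqref{LR}.
\end{proof}

\subsection{Fluctuations in the ground states}

As in the clustering theorem \cite{HK}, the gap converts commutator bounds into correlation bounds. The following version needs only short times.

\begin{lemma}\label{lem:var}
Let $M$ be self-adjoint with $\norm M\le L^2$. Suppose that $\norm{[M,\tau_t(M)]}\le\eta$ for $0\le t\le1$, where $\eta\ge1/L$. Then
\[
\norm{P^\perp MP}^2\le\psum|M_{lj}|^2\le C\eta\ln L.
\]
\end{lemma}

\begin{proof}
The first inequality bounds the operator norm by the Hilbert--Schmidt norm. By \eqref{trace},
\[
\tr P[M,\tau_t(M)]=2i\psum|M_{lj}|^2\sin(\omega t).
\]
The function $\Si(\omega)=\int_0^1t^{-1}\sin(\omega t)\,dt$ is continuous and positive on $(0,\infty)$, and it tends to $\pi/2$ at infinity. It is therefore at least $c$ on $[\Delta,\infty)$, and
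\[
\psum|M_{lj}|^2\le C\int_0^1\norm{[M,\tau_t(M)]}\frac{dt}t.
\]
We also have $\norm{[M,\tau_t(M)]}\le4t\norm H\norm M^2\le tL^{C'}$ for a constant $C'$. We use this bound for $t\le L^{-C'-1}$ and the hypothesis for larger $t$.
\end{proof}

We call a real family $a=(a_\gamma)$ \emph{admissible} if $a_{\bar\gamma}=-a_\gamma$ and $|a_\gamma|\le C/L$. The associated current
\[
J_a=i\sum_\gamma a_\gamma B_\gamma
\]
is self-adjoint. In particular, $a^k$ is admissible and $J_k=J_{a^k}$. There are $O(L^2)$ indices $\gamma$, so \eqref{LR} gives $\norm{[J_a,\tau_t(J_a)]}\le C$ for $0\le t\le1$. By Lemma \ref{lem:var},
\begin{equation}\label{varJ}
\psum|(J_a)_{lj}|^2\le C\ln L.
\end{equation}

\section{Reduction to zero flux}

We now introduce a transport of states in flux space. It is defined at every flux, whether or not $H(\theta)$ has a gap. We show that the quantities that govern it can be computed at $\theta=0$.

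\subsection{Quasi-adiabatic transport}

Let $S\ge1$ be a parameter, to be fixed in \eqref{S}. Let $g$ be the centered Gaussian density of variance $2S^2$, and let $w$ be the odd function with $w(t)=\int_t^\infty g$ for $t>0$. Then
\begin{equation}\label{fourier}
\int g(t)e^{i\omega t}dt=e^{-S^2\omega^2}=:\hat g(\omega),\qquad\int w(t)e^{i\omega t}dt=i\,\frac{1-\hat g(\omega)}\omega.
\end{equation}
For $\rho\ge1$, we also have
\begin{equation}\label{tails}
\int\big(g(t)+|w(t)|\big)e^{\rho|t|}dt\le4e^{\rho^2S^2}.
\end{equation}
Define the self-adjoint operators
\[
K_k(\theta)=\int w(t)\,\tau_t^\theta(J_k(\theta))\,dt,\qquad\bar J_k(\theta)=\int g(t)\,\tau_t^\theta(J_k(\theta))\,dt.
\]
An integration by parts gives
\begin{equation}\label{JK}
J_k(\theta)+i[H(\theta),K_k(\theta)]=\bar J_k(\theta).
\end{equation}
We consider paths that start at $0$ and consist of at most two segments, each parallel to an axis and of length at most $2\pi$. The \emph{transport} along such a path is the unitary $U$ that equals $1$ at the starting point and solves
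\[
\partial_kU=iK_k(\theta)U
\]
on a segment in direction $k$. For any differentiable family $A(\theta)$,
\begin{equation}\label{cov}
\partial_k(U^*AU)=U^*\big(\partial_kA+i[A,K_k]\big)U.
\end{equation}
The self-adjoint operators of interest are
\begin{equation}\label{EF}
\mathcal E_k=\partial_k\bar J_k+i[\bar J_k,K_k],\qquad\mathcal F=\partial_1K_2-\partial_2K_1-i[K_1,K_2].
\end{equation}
By \eqref{JK} and \eqref{cov}, $\mathcal E_k$ gives the second derivative of the transported energy. The operator $\mathcal F$ is the curvature of the transport.

\begin{proposition}\label{prop:rigid}
There is a constant $C_1\ge\lambda^2$, independent of $S$, with the following property. Let $M$ be one of $\mathcal E_1,\mathcal E_2,\mathcal F$, and let $U$ be the transport along a path from $0$ to $\theta$. Then $\norm{M(0)}\le Ce^{C_1S^2}$, and
\begin{align}
\norm{U^*M(\theta)U-M(0)}&\le Ce^{C_1S^2}L^{-\beta/3},\label{rigid1}\\
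\sup_{0\le u\le1}\norm{[M(0),\tau_u(M(0))]}&\le Ce^{C_1S^2}L^{-\beta/3}.\label{rigid2}
\end{align}
\end{proposition}

\begin{proof}
Write $B_\gamma^\theta(t)=\tau^\theta_t(e^{i\theta\cdot a_\gamma}B_\gamma)$, so that $\tau_t^\theta(J_k(\theta))=i\sum_\gamma a^k_\gamma B^\theta_\gamma(t)$. Duhamel's formula gives
\begin{equation}\label{duhamel}
\partial_kB_\gamma^\theta(t)=ia_\gamma^kB_\gamma^\theta(t)+i\int_0^t\big[\tau_s^\theta(J_k(\theta)),B_\gamma^\theta(t)\big]ds.
\end{equation}
Hence $M(\theta)$ is a sum of integrals over $t$, or over $s$ and $t$, of operators of the two forms
\begin{equation}\label{forms}
\frac1{L^2}\sum_\gamma\xi_\gamma B^\theta_\gamma(t),\qquad\frac1{L^2}\sum_{\gamma,\delta}\xi_{\gamma\delta}\big[B^\theta_\gamma(s),B^\theta_\delta(t)\big].
\end{equation}
The coefficients $\xi$ are bounded by $C$ and do not depend on $\theta$. The weights in these integrals are $g(t)$ or $w(t)$, possibly with $s$ running from $0$ to $t$, or else $g(s)w(t)$ or $w(s)w(t)$. By \eqref{tails}, they integrate $e^{C(|s|+|t|)}$ to at most $Ce^{C'S^2}$.

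It therefore suffices to estimate the operators \eqref{forms}. We use $\lesssim$ for inequalities that hold up to a factor $Ce^{CS^2}$ times an exponential in the absolute values of the time variables. Both operators in \eqref{forms} have norm $\lesssim1$, the second by \eqref{LR}. This proves the bound on $\norm{M(0)}$.

From \eqref{LR} and $|a^k_\delta|\le C/L$ we get
\[
\norm{[\tau_s^\theta(J_k(\theta)),B^\theta_\gamma(t)]}\le CL^{-1}e^{\lambda|t-s|}.
\]
Thus both $\partial_kB^\theta_\gamma(t)$ and $[B_\gamma^\theta(t),K_k(\theta)]$ have norm $\lesssim1/L$. Integrating \eqref{cov} along the path, we find
\begin{equation}\label{single}
\norm{U^*B_\gamma^\theta(t)U-B^0_\gamma(t)}\lesssim1/L.
\end{equation}
This settles \eqref{rigid1} for the first form in \eqref{forms}.

For the second form, let $\ell=L^{1/3}$. We split the sum into a near part, where $d(\gamma,\delta)\le\ell$, and a far part. By \eqref{LR}, the far part has norm $\lesssim\ell^{-\beta}$ at every flux. The near part has $O(L^2\ell^2)$ terms, and by \eqref{single} it contributes $\lesssim\ell^2/L$ to \eqref{rigid1}. Since $\ell^{-\beta}+\ell^2/L\le2L^{-\beta/3}$, this proves \eqref{rigid1}.

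For \eqref{rigid2}, we count the first form in \eqref{forms} as a near part. Any commutator involving a far part has norm $\lesssim\ell^{-\beta}$. In a commutator of two near parts, the Leibniz rule bounds each term by a bounded number of norms $\|[B^0_\gamma(t),B^0_{\gamma'}(t'+u)]\|$. Here $\gamma$ is an index of the first part and $\gamma'$ is an index of the second. For given $\gamma,\gamma'$ there are $O(\ell^4)$ choices of the remaining indices. By \eqref{LR}, the total is $\lesssim L^{-4}\ell^4L^2=L^{-2/3}$.
\end{proof}

From now on, we fix
\begin{equation}\label{S}
S^2=\frac{\beta\ln L}{6C_1}.
\end{equation}
Then $e^{C_1S^2}=L^{\beta/6}$, so the right-hand sides of \eqref{rigid1} and \eqref{rigid2} equal $CL^{-\beta/6}$. Moreover,
\begin{equation}\label{ghat}
0\le\hat g(\omega)\le L^{-c}\qquad\text{for }\omega\ge\Delta.
\end{equation}
Lemma \ref{lem:var} and \eqref{rigid2} give
\begin{equation}\label{Foff}
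\norm{P^\perp\mathcal F(0)P}\le CL^{-c}.
\end{equation}

\subsection{Evaluation at zero flux}

For admissible $a,a'$, define the real bilinear form
\begin{equation}\label{D}
\mathcal D(a,a')=-\sum_\gamma a_\gamma a'_\gamma\tr(PB_\gamma)-2\psum\frac{\re\big((J_a)_{jl}(J_{a'})_{lj}\big)}\omega.
\end{equation}
By second-order perturbation theory, $\mathcal D(a^k,a^k)$ is the second derivative of $E_1+\dots+E_q$ with respect to $\theta_k$. We call it the stiffness.

\begin{lemma}\label{lem:eval}
We have
\[
\big|\tr P\mathcal E_k(0)-\mathcal D(a^k,a^k)\big|\le CL^{-c},\qquad\big|\tr P\mathcal F(0)-q\sigma\big|\le CL^{-c}.
\]
\end{lemma}

\begin{proof}
Let $z_{kk'}=(J_k)_{jl}(J_{k'})_{lj}$, and abbreviate $\hat g=\hat g(\omega)$. By \eqref{trace},
\[
\tr P[\tau_s(J_k),\tau_t(J_{k'})]=2i\psum\im\big(z_{kk'}e^{i\omega(t-s)}\big).
\]
Inserting this into \eqref{duhamel}, we obtain, at $\theta=0$,
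\begin{equation}\label{second}
\tr P\,\partial_k\big(\tau_t^\theta(J_{k'}(\theta))\big)=-\sum_\gamma a^k_\gamma a^{k'}_\gamma\tr(PB_\gamma)+2\psum\frac{\re\big(z_{kk'}(e^{i\omega t}-1)\big)}\omega.
\end{equation}
By \eqref{fourier},
\[
(\bar J_k)_{lj}=\hat g\,(J_k)_{lj},\qquad(K_k)_{lj}=i(1-\hat g)\,\omega^{-1}(J_k)_{lj}.
\]
We integrate \eqref{second} against $g$, and we evaluate the commutator in \eqref{EF} by \eqref{trace}. This gives
\[
\tr P\mathcal E_k(0)=-\sum_\gamma(a_\gamma^k)^2\tr(PB_\gamma)-2\psum\big((1-\hat g)+\hat g(1-\hat g)\big)\frac{z_{kk}}\omega.
\]
Integrating \eqref{second} against $w$ instead, and using $\int w=0$ and $z_{21}=\overline{z_{12}}$, we get
\[
\tr P\mathcal F(0)=\psum\big(-4(1-\hat g)+2(1-\hat g)^2\big)\frac{\im z_{12}}{\omega^2}.
\]
Comparison with \eqref{D} and \eqref{kubo} shows that
\[
\tr P\mathcal E_k(0)-\mathcal D(a^k,a^k)=2\psum\hat g^2\frac{z_{kk}}\omega,\qquad\tr P\mathcal F(0)-q\sigma=2\psum\hat g^2\frac{\im z_{12}}{\omega^2}.
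\]
Both sums are at most $CL^{-c}$ in absolute value, by \eqref{ghat}, \eqref{varJ}, and the Cauchy--Schwarz inequality.
\end{proof}

\section{Insertion of a flux quantum}

Let $U_k(\theta)$, for $\theta\in[-2\pi,2\pi]$, be the transport along the straight path from $0$ to $\theta e_k$. The unitary
\begin{equation}\label{W}
W_k=G_k^*\,U_k(2\pi)
\end{equation}
inserts one flux quantum and then removes it by a gauge transformation. In this section we prove that it almost preserves the ground-state space.

\begin{proposition}\label{prop:return}
For $k=1,2$, we have $\norm{[W_k,P]}\le CL^{-c}$.
\end{proposition}

\subsection{Vanishing of the stiffness}

\begin{lemma}\label{lem:stiff}
For $k=1,2$, we have $|\mathcal D(a^k,a^k)|\le CL^{-c}$.
\end{lemma}

\begin{proof}
We establish two properties of $\mathcal D$. The first is gauge invariance: if $a$ and $\nabla f$ are admissible, then
\begin{equation}\label{Dgauge}
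\mathcal D(a,\nabla f)=0.
\end{equation}
Indeed, $J_{\nabla f}=i[N_f,H]$ by \eqref{Nf}, so $(J_{\nabla f})_{lj}=-i\omega(N_f)_{lj}$. By \eqref{trace} and \eqref{Nf}, the second term of \eqref{D} equals
\[
-2\psum\im\big((J_a)_{jl}(N_f)_{lj}\big)=i\tr P[J_a,N_f]=\sum_\gamma a_\gamma(\nabla f)_\gamma\tr(PB_\gamma).
\]
This cancels the first term.

The second property is locality. Suppose that $a,a'$ are admissible and that $d(\gamma,\delta)\ge L/10$ whenever $a_\gamma a'_\delta\ne0$. We claim that
\begin{equation}\label{Dlocal}
|\mathcal D(a,a')|\le CL^{-c}.
\end{equation}
The first term of \eqref{D} vanishes. Let $K_{a'}=\int w(t)\tau_t(J_{a'})dt$. By \eqref{LR}, \eqref{tails}, and \eqref{S},
\[
\norm{[J_a,K_{a'}]}\le Ce^{\lambda^2S^2}L^{-\beta}\le CL^{-c}.
\]
On the other hand, \eqref{trace} and \eqref{fourier} give
\[
i\tr P[J_a,K_{a'}]=-2\psum\big(1-\hat g(\omega)\big)\frac{\re\big((J_a)_{jl}(J_{a'})_{lj}\big)}\omega.
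\]
By \eqref{ghat} and \eqref{varJ}, this differs from $\mathcal D(a,a')$ by at most $CL^{-c}$. This proves \eqref{Dlocal}.

Now write $a^k=a+\tilde a$, where $a$ is the restriction of $a^k$ to the indices with $x_\gamma^k\in[0,L_k/2)$. Let $f$ be the function of $x^k$ that equals $x^k/L_k$ on the arc $[-L_k/8,5L_k/8]$ and is interpolated linearly on the complementary arc. Its increments are at most $C/L$, so $\nabla f$ is admissible. Since $L\ge100D$, we have $(\nabla f)_\gamma=a_\gamma^k$ whenever $x_\gamma^k$ is within distance $L/10$ of $[0,L_k/2)$. By \eqref{Dgauge} and \eqref{Dlocal},
\[
|\mathcal D(a,a^k)|=|\mathcal D(a,a^k-\nabla f)|\le CL^{-c}.
\]
The same argument on the other half of the torus bounds $\mathcal D(\tilde a,a^k)$.
\end{proof}

\subsection{Return to the ground-state space}

\begin{proof}[Proof of Proposition \ref{prop:return}]
Consider the transported energy
\[
h(\theta)=\tr\big(P\,U_k(\theta)^*H(\theta e_k)U_k(\theta)\big).
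\]
By \eqref{JK} and \eqref{cov}, $h''(\theta)=\tr\big(PU_k(\theta)^*\mathcal E_k(\theta e_k)U_k(\theta)\big)$. Combining \eqref{rigid1} with Lemmas \ref{lem:eval} and \ref{lem:stiff}, we get $|h''|\le CL^{-c}$ on $[-2\pi,2\pi]$. Hence
\begin{equation}\label{energy}
h(2\pi)+h(-2\pi)-2h(0)\le CL^{-c}.
\end{equation}
For any orthogonal projection $P'$ of rank $q$, the gap \eqref{gap} implies
\begin{equation}\label{kyfan}
\begin{aligned}
\tr HP'-\tr HP&=\tr\big((H-E_q)P^\perp P'\big)+\tr\big((E_q-H)P(1-P')\big)\\
&\ge\Delta\tr(P^\perp P').
\end{aligned}
\end{equation}
By \eqref{gauge}, $h(2\pi)=\tr HP'$ with $P'=W_kPW_k^*$. Likewise, $h(-2\pi)$ is the trace of $H$ against a projection of rank $q$, so $h(-2\pi)\ge h(0)$. It follows from \eqref{energy} and \eqref{kyfan} that
\[
\Delta\norm{P^\perp W_kP}_{\rm HS}^2\le CL^{-c}.
\]
Finally, $\norm{PW_kP^\perp}_{\rm HS}^2$ and $\norm{P^\perp W_kP}_{\rm HS}^2$ are both equal to $q-\norm{PW_kP}^2_{\rm HS}$.
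\end{proof}

\section{Computing the holonomy and completing the argument}

We compute the transport around the square $[0,2\pi]^2$ in two ways. Let $U(\theta_1,\theta_2)$ be the transport along $0\to(\theta_1,0)\to(\theta_1,\theta_2)$, and let $\tilde U(\theta_1)$ be the transport along $0\to(0,2\pi)\to(\theta_1,2\pi)$. Set
\[
R(\theta_1)=\tilde U(\theta_1)^*\,U(\theta_1,2\pi).
\]
Then $R(0)=1$, and $R(2\pi)$ is the holonomy around the square.

First, \eqref{gauge} implies $K_{k'}(\theta+2\pi e_k)=G_kK_{k'}(\theta)G_k^*$. Therefore
\begin{align*}
U(2\pi,2\pi)&=G_1U_2(2\pi)G_1^*\,U_1(2\pi)=G_1G_2W_2W_1,\\
\tilde U(2\pi)&=G_2U_1(2\pi)G_2^*\,U_2(2\pi)=G_2G_1W_1W_2.
\end{align*}
Since $G_1$ and $G_2$ commute,
\begin{equation}\label{hol1}
R(2\pi)=W_2^*W_1^*W_2W_1.
\end{equation}

Second, let $Q=(\partial_1-iK_1)U$, which vanishes at $\theta_2=0$. We have $(\partial_2-iK_2)U=0$ and $[\partial_2-iK_2,\partial_1-iK_1]=i\mathcal F$. Hence $(\partial_2-iK_2)Q=i\mathcal FU$, that is,
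\[
\partial_2(U^*Q)=iU^*\mathcal FU.
\]
Moreover, $R'(\theta_1)=\tilde U(\theta_1)^*Q(\theta_1,2\pi)$. It follows that
\[
R'(\theta_1)=iR(\theta_1)\int_0^{2\pi}(U^*\mathcal FU)(\theta_1,\theta_2)\,d\theta_2.
\]
By \eqref{rigid1}, the integral differs from $2\pi\mathcal F(0)$ by at most $CL^{-c}$. Differentiating $R(\theta_1)e^{-2\pi i\theta_1\mathcal F(0)}$, we conclude that
\begin{equation}\label{hol2}
\norm{R(2\pi)-e^{4\pi^2i\mathcal F(0)}}\le CL^{-c}.
\end{equation}

We now compress both expressions to the $q$-dimensional range of $P$. On this space, let $\hat W_k=PW_kP$ and $\hat{\mathcal F}=P\mathcal F(0)P$. By Proposition \ref{prop:return},
\begin{equation}\label{almostunitary}
\hat W_k^*\hat W_k=1+O(L^{-c}),\qquad PR(2\pi)P=\hat W_2^*\hat W_1^*\hat W_2\hat W_1+O(L^{-c}),
\end{equation}
where we used \eqref{hol1}. By \eqref{hol2}, \eqref{Foff}, and Duhamel's formula,
\[
PR(2\pi)P=e^{4\pi^2i\hat{\mathcal F}}+O(L^{-c}).
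\]
The matrices $\hat W_k$ and $e^{4\pi^2i\hat{\mathcal F}}$ have norm at most one. Taking determinants gives
\[
e^{4\pi^2i\tr\hat{\mathcal F}}=|\det\hat W_1|^2\,|\det\hat W_2|^2+O(L^{-c})=1+O(L^{-c}).
\]
Thus $\dist(2\pi\tr\hat{\mathcal F},\Z)\le CL^{-c}$. By Lemma \ref{lem:eval}, $\tr\hat{\mathcal F}=q\sigma+O(L^{-c})$. This completes the proof of Theorem \ref{thm}. \qed

\section{Proof of Corollary \ref{cor}}

Conjugation by $\mathcal T$ permutes the operators $B_\gamma$ and leaves their coefficients $a^k_\gamma$ unchanged. Hence $\mathcal T$ commutes with every $H(\theta)$, and therefore with $P$ and $U_1(2\pi)$. On the sector of charge $N$, we have $\mathcal TG_1\mathcal T^*=e^{-2\pi iN/L_1}G_1$. By \eqref{W},
\[
\mathcal T\hat W_1\mathcal T^*=e^{2\pi iN/L_1}\hat W_1.
\]
For $L\ge C$, the matrix $\hat W_1$ is invertible by \eqref{almostunitary}. Taking determinants on the range of $P$ gives $e^{2\pi iqN/L_1}=1$, so $qN/L_1\in\Z$. If $N/(L_1L_2)=r/s$, this says that $s$ divides $qrL_2$, which proves the last claim. \qed

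\appendix

\section{Coulomb and power-law potentials on the torus}\label{app}

Let $\alpha>0$, and let $\varphi\in C^2(\R^2)$ be real and even, with
\[
|\nabla^p\varphi(z)|\le C\jb{|z|}^{-\alpha-p},\qquad p=0,1,2.
\]
For example, $\varphi(z)$ may be any multiple of $|z|^{-\alpha}$ outside an arbitrarily small fixed ball. The Coulomb potential corresponds to $\alpha=1$, and $\varphi(0)$ plays the role of the on-site repulsion. Constants in this appendix depend on $\varphi$ and on the orbital positions chosen below.

With $\mathbb L=L_1\Z\times L_2\Z$, the periodization of $\varphi$ is
\[
\varphi_L(z)=\varphi(z)+\frac12\sum_{y\in\mathbb L\setminus\{0\}}\big(\varphi(z+y)+\varphi(z-y)-2\varphi(y)\big).
\]
For $z$ in the centered fundamental domain, each summand is $O(|z|^2|y|^{-2-\alpha})$. The same bound holds for fixed $z$ and large $|y|$. The series therefore converges absolutely, and $|\varphi_L|\le C$ on the fundamental domain.

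The function $\varphi_L$ is even, and we check that it is periodic. Its gradient is the limit of the sums $\sum_y\nabla\varphi(z+y)$ over the boxes $|y^k|\le ML_k$ as $M\to\infty$. Shifting $z$ by $L_ke_k$ changes such a sum by $O(M)$ terms of size $O(M^{-1-\alpha})$. Hence $\varphi_L(z+L_ke_k)-\varphi_L(z)$ is constant. By evenness, it vanishes at $z=-L_ke_k/2$. Finally,
\[
|\nabla^2\varphi_L(z)|\le\sum_{y\in\mathbb L}|\nabla^2\varphi(z+y)|\le C\jb{\dist(z,\mathbb L)}^{-2-\alpha}.
\]

Assign to each orbital a fixed position in the unit cell, and let $X(x)$ be the resulting position of the site $x$ on the torus. For $v(x,y)=\varphi_L(X(x)-X(y))$, the last bound gives
\[
v''(x,y)\le C\jb{d(x,y)}^{-2-\alpha}.
\]
Thus the first condition in \eqref{ass} holds for every $\beta\in(0,1]$ with $\beta<\alpha$. The second holds if $\mu$ is polynomially bounded in $L$, which allows for disorder and a neutralizing background.

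\end{document}
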